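# Mod-ℓ birational anabelian geometry of finitely generated fields of characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be finitely generated over $\mathbb Q$ and not a number field. We prove that, for any one prime $\ell$, the group $K^\times/\ell$ and the relation $\{a,b\}=0$ in $K_2^M(K)/\ell$ determine $K$ functorially. Hence $K$ is determined by a two-step nilpotent quotient, of exponent 4, of its absolute Galois group. It is also determined by its Witt ring. The result includes function fields of curves over number fields.

## 1. Introduction

Grothendieck's birational conjecture says that a field finitely generated over $\mathbb Q$ is determined by its absolute Galois group. Bogomolov [Bo] proposed that, over algebraically closed constants, a two-step nilpotent quotient should suffice. We settle the problem that combines the two: does such a quotient, even modulo $\ell$, determine a field finitely generated over $\mathbb Q$?

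### Previous results

* The full absolute Galois group suffices, by Neukirch and Uchida for number fields and by Pop [P1] in general. Mochizuki's pro-$p$ theorem [Mo] retains the full Galois group of the base field.
* For number fields the three-step solvable quotient suffices (Saïdi–Tamagawa [ST]), and the two-step nilpotent quotient does not (Koymans–Pagano [KP]). A solvable version for finitely generated fields, with the number of steps depending on the dimension, is announced in [Sa].
* Over algebraically closed constants, in transcendence degree at least two, OpenAI [O1, O2] recently proved the pro-$\ell$ and mod-$\ell$ reconstruction conjectures. This followed work of Bogomolov–Tschinkel [BT], Pop [P3] and Topaz [T2]. These theorems do not apply here by base change. The data of $K$ do not provide those of $K\overline{\mathbb Q}$, and for a curve $K_2^M(K\overline{\mathbb Q})/\ell=0$.
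* Cadoret and Pirutka [CP] ask when the Milnor ring determines a field. Topaz [T3] proved that the *integral* Milnor ring determines finitely generated fields of absolute transcendence degree at least two.
* Gładki and Marshall [GM] showed that the Witt ring of a finitely generated field detects its Abhyankar valuations, apart from those with finite residue field of characteristic 2. They deduced invariants of Witt equivalence.

### New results

Fix a prime $\ell$. For a field $F$ put
$$V_F=F^\times/\pm F^{\times\ell},\qquad A_F=\operatorname{Hom}(V_F,\mathbb F_\ell),$$
and give $A_F$ the compact topology of pointwise convergence. Say that $\chi,\psi\in A_F$ *commute* if
$$\chi(x)\psi(1-x)=\chi(1-x)\psi(x)\quad\text{for all }x\ne0,1.$$
A linear isomorphism $\alpha:V_K\to V_L$ is *admissible* if $\chi\mapsto\chi':=\chi\circ\alpha^{-1}$ preserves commutation in both directions. A field embedding $\sigma$ induces a map $\sigma_*$ on $V$.

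**Theorem A.** *Let $K$ be finitely generated over $\mathbb Q$, of positive transcendence degree, and let $L$ be any finitely generated field. Every admissible $\alpha:V_K\to V_L$ equals $\varepsilon\sigma_*$ for a unique field isomorphism $\sigma:K\to L$ and a unique $\varepsilon\in\mathbb F_\ell^\times$.*

No roots of unity are assumed in Theorem A.

Let $\mathcal G_F^c$ be the quotient of the absolute Galois group of $F$ by the common kernel of its continuous homomorphisms to the Heisenberg group $U_3(\mathbb F_\ell)$. It has nilpotency class at most two, and exponent dividing $\ell$ (dividing 4 if $\ell=2$).

**Theorem B.** *Let $K,L$ be finitely generated over $\mathbb Q$, with $K$ not a number field.*

1. *Every isomorphism $K^\times/\ell\to L^\times/\ell$ that preserves the vanishing of symbols in $K_2^M/\ell$, in both directions, is a scalar multiple of the map induced by a unique isomorphism $K\to L$.*
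2. *If $\mu_\ell\subset K,L$ and $\mathcal G^c_K\cong\mathcal G^c_L$, then $K\cong L$. In particular, taking $\ell=2$, the maximal metabelian Galois group determines $K$ in every dimension.*
3. *Let $\tilde K/K$ and $\tilde L/L$ be Galois extensions containing $\mu_\ell$ and closed under $\ell$-th roots. Every isomorphism of their profinite Galois groups is induced by a unique isomorphism $\tilde K\to\tilde L$ carrying $K$ onto $L$. This includes the maximal pro-2 extensions.*
4. *The Witt rings $W(K)$ and $W(L)$ are isomorphic if and only if $K\cong L$.*

Number fields must be excluded. Part (2) fails for them by [KP], and the quadratic fields form only seven Witt classes (see [GM, §8]). Fields $K$ of positive characteristic are not treated here.

### Method

We begin with the idea of [GM]: construct valuations from rigid elements, and use Abhyankar's inequality to make them correspond (§2). The main new work concerns curves. We show that the correspondence preserves arcs in Berkovich curves, then residue characteristics, then $p$-adic distances (§4). An auxiliary polynomial and the product formula make it algebraic (§5). Higher dimensions follow by induction (§6).

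## 2. Valuations

For a valuation $v$ of $F$, let $Fv$ be its residue field. Let $I_v\subset D_v\subset A_F$ be the annihilators of the units $U_v$ and of the principal units $U_v^1$. Elements of some $I_v$ are called *valuative*. If $v$ has value group $\mathbb Z$, then $I_v$ is spanned by $\chi_v=v\bmod\ell$. We use three elementary facts.

* $D_v/I_v=A_{Fv}$, and elements of $D_v$ commute exactly when their images do.
* If $w$ refines $v$, then $I_v\subset I_w\subset D_w\subset D_v$.
* If $v,w$ are incomparable with finest common coarsening $u$, the approximation theorem gives $U^1_vU^1_w=U_u$. Hence $D_v\cap D_w=I_u$.

The one deeper input is the mod-$\ell$ form of the rigid element theorem of [AEJ]. It holds for every field and every $\ell$ ([T1]; see also [O2, §2.1]).

**Rigidity theorem.** *If $\chi,\psi\in A_F$ commute, there is a valuation $v$ with $\chi,\psi\in D_v$ such that their images in $D_v/I_v$ are linearly dependent.*

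Write $\operatorname{Cen}(\chi)$ for the set of characters commuting with $\chi$. The *ultralimit* of valuations $\nu_i$ along a nonprincipal ultrafilter is the valuation whose ring consists of the elements lying in most of the rings $\mathcal O_{\nu_i}$.

**Lemma 1.**

(a) *If $\chi\in I_\nu\cap D_v$, and $\chi\notin I_u$ for every proper coarsening $u$ of $v$, then $\nu$ refines $v$.*

(b) *If $0\neq\chi\in I_\nu$, there is a coarsening $v$ of $\nu$ with $\chi\in I_v$ and $\operatorname{Cen}(\chi)=D_v$. If $\nu$ has rank one, then $v=\nu$.*

(c) *If $\operatorname{Cen}(\chi)$ is noncommutative, then $\chi$ is valuative.*

(d) *If $\chi_i\in I_{\nu_i}$ and $\chi_i\to\chi$, then $\chi\in I_\nu$ for every ultralimit $\nu$ of the $\nu_i$.*

*Proof.* Part (a) follows from the facts above, and (d) from the definition. For (b) and (c) we follow [T3].

(b) Coarsen $\nu$ by the largest convex subgroup killed by $\chi$, obtaining $v$. Clearly $D_v\subset\operatorname{Cen}(\chi)$. Let $\psi$ commute with $\chi$, and let $v(x)>0$. If $\chi(x)\ne0$, commutation gives $\psi(1-x)=0$. Otherwise choose $y$ with $0<v(y)<v(x)$ and $\chi(y)\ne0$. Then $(1-x)(1-y)=1-z$ with $v(z)=v(y)$, so again $\psi(1-x)=0$.

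(c) Take noncommuting $\psi_1,\psi_2\in\operatorname{Cen}(\chi)$, and let $v_i$ be given by the rigidity theorem for $\chi,\psi_i$. Suppose $\chi$ is not valuative. Then $\psi_i-c_i\chi\in I_{v_i}$ for some scalars $c_i$, and $v_1,v_2$ are comparable. Both differences lie in the inertia space of the finer valuation, so they commute. Hence $\psi_1,\psi_2$ commute, a contradiction. ∎

Let $\dim F$ be the Kronecker dimension: the transcendence degree over the prime field, plus one in characteristic zero. Abhyankar's inequality reads
$$\operatorname{rk}_{\mathbb Q}(vF)+\dim Fv\le\dim F.$$
If $F$ is finitely generated and equality holds, then $vF$ and $Fv$ are finitely generated [GM, §6]. A *prime divisor* is a valuation with equality and with value group $\mathbb Z$.

An infinite finitely generated field $F$ has infinitely many prime divisors. For two of them, $\operatorname{Cen}(\chi_v)\cap\operatorname{Cen}(\chi_w)=D_v\cap D_w=0$. So $A_F$ is nonzero and has trivial centre.

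The next argument is the mod-$\ell$ version of the one in [GM, §7].

**Proposition 2.** *Let $\alpha:V_K\to V_L$ be admissible, with $K,L$ finitely generated and $K$ infinite. Then $\dim K=\dim L=:d$, and $\operatorname{char}K=\ell$ if and only if $\operatorname{char}L=\ell$. If $d\ge2$, then:*

(a) *There is a bijection $v\mapsto v'$ of prime divisors matching the spaces $I$ and $D$. It induces admissible maps $\alpha_v:V_{Kv}\to V_{Lv'}$.*

(b) *$\operatorname{char}K=0$ if and only if $\operatorname{char}L=0$.*

*Proof.* We first prove $\dim L\ge d=\dim K$ by induction, allowing $L$ to be any field. If $d=1$, then $A_L$ is noncommutative, so $L$ is not algebraic over a finite field.

Let $d\geq2$ and let $v$ be a prime divisor of $K$. Then $D_v=\operatorname{Cen}(\chi_v)$ is noncommutative, with centre $I_v$. Lemma 1(c),(b) gives a nontrivial valuation $w$ of $L$ such that $\chi_v'\in I_w$ and $D_w$ is the image of $D_v$. Since $I_w$ is central in $D_w$, it is the image of $I_v$. We obtain an admissible map $V_{Kv}\to V_{Lw}$, and so
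$$\dim L\ge\operatorname{rk}_{\mathbb Q}(wL)+\dim Lw\ge1+(d-1).$$
When $L$ is finitely generated, symmetry gives equality. Thus $w$ is a prime divisor, and (a) follows.

A global field has two independent commuting characters exactly when some finite place has $\dim D_v=2$, by the rigidity theorem. This happens exactly when the characteristic is not $\ell$. For $d\ge2$, the characteristic is $\ell$ when all prime divisors have residue characteristic $\ell$, and is zero when some but not all do. Induction finishes the proof. ∎

**Lemma 3.** *Let $\theta_1,\theta_2:K\to M$ be embeddings of fields finitely generated over $\mathbb Q$, and let $\varepsilon\in\mathbb F_\ell^\times$. If $\theta_{1*}-\varepsilon\theta_{2*}$ has finite image, then $\theta_1=\theta_2$.*

*Proof.* Suppose $\theta_1x\ne\theta_2x$. By Cassels [Ca], $M$ embeds in some $\mathbb Q_p$ so that finitely many prescribed nonzero elements become units. Prescribe $\theta_1x$, $\theta_1x-\theta_2x$ and representatives of the finite image.

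The normalized discrete valuations $v_i=v_p\circ\theta_i$ satisfy $v_1\equiv\varepsilon v_2\pmod\ell$, so they are equal by approximation. Choose $m\in\mathbb Z$ with $v_1(x-m)>0$. Then $\theta_1x\equiv m\equiv\theta_2x\pmod p$, a contradiction. ∎

**Reduction.** Lemma 3 gives the uniqueness in Theorem A. By Proposition 2, $L$ has characteristic zero and the same transcendence degree as $K$. It now suffices to show that every admissible map between such fields is a scalar multiple of the map induced by an *embedding*. Indeed, the embeddings obtained for $\alpha$ and $\alpha^{-1}$ are then mutually inverse, by Lemma 3.

## 3. Number fields

The following is a variant of a theorem of Smit [Sm].

**Lemma 4.** *Let $E,E'$ be number fields and let $\alpha:V_E\to V_{E'}$ be admissible. Suppose that a bijection $\mathfrak P\mapsto\mathfrak P'$ of finite places matches inertia spaces, and preserves the residue characteristic with finitely many exceptions. Then $\alpha=\varepsilon\sigma_*$ for a scalar $\varepsilon$ and an isomorphism $\sigma$ inducing this bijection.*

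*Proof.* Decomposition spaces match by Lemma 1(b). Let $N/\mathbb Q$ be finite Galois and contain $E$, $E'$ and $\mu_{2\ell}$. Write $\iota:E\to N$ for the inclusion.

Fix $\chi\in A_N$. By Kummer theory and Chebotarev's theorem, $\chi$ is a limit of characters $\chi_i\in D_{\mathfrak Q_i}\setminus I_{\mathfrak Q_i}$, where the places $\mathfrak Q_i$ lie over primes $p_i\to\infty$ that split completely in $N$. Put $\mathfrak P_i=\mathfrak Q_i|_E$.

For large $i$ the place $\mathfrak P_i'$ lies over $p_i$, so it is the pullback of $\mathfrak Q_i$ under an embedding $\tau_i:E'\to N$. Both $\chi_i\tau_{i*}\alpha$ and $\chi_i\iota_*$ generate the line $D_{\mathfrak P_i}/I_{\mathfrak P_i}$. Thus
$$\chi_i\circ(\tau_{i*}\alpha-\varepsilon_i\iota_*)\in I_{\mathfrak P_i}$$
for some $\varepsilon_i\ne0$. Passing to a subsequence gives $\chi\circ(\tau_*\alpha-\varepsilon\iota_*)=0$ for some pair $(\tau,\varepsilon)$.

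So finitely many closed subgroups, indexed by the pairs $(\tau,\varepsilon)$, cover $A_N$. One of them is open, and for that pair $\tau_*\alpha-\varepsilon\iota_*$ has finite image. By Lemma 3, an element of $\operatorname{Gal}(N/\mathbb Q)$ fixes $E$ pointwise exactly when it fixes $\tau E'$ pointwise. Hence $\tau E'=E$, and we identify the two fields.

The kernel of $V_E\to V_N$ is finite, so $\delta=\alpha-\varepsilon$ has finite image. Consequently $\chi_{\mathfrak P}\circ\delta=0$, and so $\mathfrak P'=\mathfrak P$, for almost all $\mathfrak P$. The dual of $\delta$ therefore preserves almost all $D_{\mathfrak P}$. Its image is finite and these spaces meet pairwise in zero, so it kills almost all of them.

By Chebotarev's theorem, every class in the image of $\delta$ becomes an $\ell$-th power in $E(\mu_{2\ell})$. Such a class is zero in $V_E$. Hence $\delta=0$. ∎

## 4. Curves: the $p$-adic geometry

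In §§4–5, $K=k(C)$ and $L=k'(C')$, where $C,C'$ are smooth projective geometrically connected curves over number fields, and $\alpha$ is admissible.

A prime divisor of $K$ is *horizontal* if it is $\operatorname{ord}_P$ for a closed point $P\in C$. Otherwise it is *vertical*, and lies over a finite place of $k$. A *flag* $(P,\mathfrak P)$ is the composite of $\operatorname{ord}_P$ with a finite place $\mathfrak P$ of $k(P)$.

### 4.1. Berkovich curves

We recall standard facts; see [Be, Ch. 4] and [MN, §§2–3]. Let $\mathfrak p$ be a finite place of $k$, with uniformizer $\pi\in k$. The points of the Berkovich curve $X_{\mathfrak p}$ of $C_{k_{\mathfrak p}}$ are the rank-one valuations of $K$ over $\mathfrak p$ and the flags over $\mathfrak p$. We call vertical divisors and flags *special* points.

A point $\xi$ defines $\operatorname{val}_\xi:K^\times\to[-\infty,\infty]$, normalized by $\operatorname{val}_\xi\pi=1$. For a flag, $\operatorname{val}_\xi h$ is the value of $h(P)$ at $\mathfrak P$. The topology is that of pointwise convergence. Put $X=\bigsqcup_{\mathfrak p}X_{\mathfrak p}$.

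**(B1)** Every valuation of $K$ that is nontrivial on $k$ refines exactly one point of $X$. Proper coarsenings of points are trivial or horizontal. If $\nu_i$ refines $\xi_i$, and an ultralimit of the $\nu_i$ refines $\xi\in X_{\mathfrak p}$, then $\xi_i\to\xi$ along the ultrafilter. To check this, test the valuation rings on a generator of a power of $\mathfrak p$ and on the elements $h^n\pi^{-m}$.

**(B2)** Take finitely many vertical divisors over $\mathfrak p$ and finitely many closed points of $C$. There is a regular projective model over $\mathcal O_{k,\mathfrak p}$ on which these divisors appear, and on which the special fibre together with the closures of the points has strict normal crossings. We call such a model *adapted*.

Its skeleton is a connected finite graph in $X_{\mathfrak p}$. The vertices are the components of the special fibre and the flags of the chosen points. These flags are leaves. A crossing with local equations $s,t$ gives an edge, whose interior consists of the monomial valuations $v_{a,b}$ with weights $a,b>0$ on $s,t$, up to scale. For coprime integers $a,b$, the valuation $v_{a,b}$ is a prime divisor.

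A point $\xi$ centred at the crossing retracts to the point of the edge with weights $(\operatorname{val}_\xi s,\operatorname{val}_\xi t)$. No other point retracts to the interior of that edge, or to a flag at its end.

**(B3)** If $C$ has good reduction at $\mathfrak p$, any two points of $X_{\mathfrak p}$ are joined by a unique arc $[\xi,\xi_1]$. An arc from a point to a skeleton enters the skeleton at the retraction of that point. Let $o$ be the special fibre of the smooth model, viewed as a point. The components of $X_{\mathfrak p}\setminus\{o\}$ are the fibres of reduction over closed points. Over rational points they are open unit discs.

At a crossing, every ordering of $\mathbb Z^2$ with both basis vectors positive defines a monomial valuation with value group $\mathbb Z^2$, sending $s,t$ to that basis. Call these valuations *toric*. Every flag is toric, and every interior point of an edge has a toric refinement.

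### 4.2. Matching points and arcs

Let $J\subset A_K$ be the closure of the union of the $I_v$ over all prime divisors $v$. The use of this closure goes back to Pop [P2]. It corresponds under $\alpha$ to the analogous set for $L$, and its elements are valuative by Lemma 1(d).

If $\nu$ is toric, then $I_\nu\subset J$. Indeed, let $0\ne\chi\in I_\nu$. Primitive vectors in a fixed nonzero class modulo $\ell$ have dense slopes. So we may choose coprime positive $(a,b)\equiv(\chi(s),\chi(t))$ approaching the ordering of $\nu$. For fixed $h$ with $\nu(h)=(i,j)$, eventually $v_{a,b}(h)=ai+bj$. Thus $\chi_{v_{a,b}}\to\chi$.

**Proposition 5.** *Horizontal divisors $P$ correspond to horizontal divisors $P'$. There is a bijection $\Phi$ between the special points for $K$ and for $L$ that matches the spaces $I$ and $D$. It takes vertical divisors to vertical divisors, and the flags of $P$ onto the flags of $P'$.*

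*Proof.* Divisors of residue characteristic $\ell$ correspond, by Proposition 2. We claim that any other prime divisor $v$ is horizontal exactly when $\chi_v$ is a limit of their inertia characters.

If $v=\operatorname{ord}_P$, apply the approximation above to a flag $(P,\mathfrak P)$ with $\mathfrak P\mid\ell$. Conversely, Lemma 1(d),(a) shows that a limit $\chi_v$ forces $v$ to have a refinement of residue characteristic $\ell$. So $Kv$ has characteristic zero. This proves the claim.

Now take $\chi\in I_{(P,\mathfrak P)}\setminus I_P$. Since $\chi\in J$, the character $\chi'\in D_{P'}\setminus I_{P'}$ is valuative. By Lemma 1(a), it lies in the inertia space of a flag $(P',\mathfrak P')$. By symmetry, $\alpha_P$ matches the inertia lines of all finite places bijectively. It matches their decomposition spaces by Lemma 1(b). ∎

Put $J^\circ=J\setminus\bigcup_PI_P$. This set is also preserved by $\alpha$. By (B1) and Lemma 1(a), each $\chi\in J^\circ$ lies in $D_\xi$ for exactly one point $\xi=:\rho(\chi)$, and every $\nu$ with $\chi\in I_\nu$ refines this point. By Lemma 1(d) and (B1),
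$$\rho:J^\circ\to X\quad\text{is continuous.}$$
If $\rho(\chi)$ is special, then $\rho(\chi')=\Phi\rho(\chi)$.

**Proposition 6.** *There is a bijection $\mathfrak p\mapsto\mathfrak p'$ such that $\Phi$ takes special points over $\mathfrak p$ to special points over $\mathfrak p'$. If both curves have good reduction there, then for special points*
$$\xi\in[\xi_1,\xi_2]\iff\Phi\xi\in[\Phi\xi_1,\Phi\xi_2].$$

*Proof.* We extend $\Phi$ continuously over an edge of a skeleton. Choose its equations $s,t$ so that $s=0$ is vertical.

Let $\xi$ be an interior point of irrational slope. It is toric of rank one. Choose $0\ne\chi\in I_\xi$. Then $\chi\in J^\circ$, and we put $\Phi\xi=\rho(\chi')$. By Lemma 1(b), $D_\xi=\operatorname{Cen}(\chi)$ maps into $D_{\Phi\xi}$. The point $\Phi\xi$ is not special, since otherwise $\xi=\rho(\chi)$ would be special. Now $\rho(\psi')=\Phi\rho(\psi)$ holds for all $\psi\in J^\circ$ with $\rho(\psi)$ on the closed edge.

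Let interior points $\xi_i$ converge to a point $\xi$ of the closed edge. Choose toric refinements $\nu_i$, and $\chi_i\in I_{\nu_i}$ with $\chi_i(s)=1$. Then $\chi_i\in J^\circ$ and $\rho(\chi_i)=\xi_i$. After passing to a subsequence, $\chi_i\to\chi\in J$ with $\chi(s)=1$. An ultralimit $\nu$ of the $\nu_i$ refines $\xi$, and $\chi\in I_\nu$.

Suppose $\chi\in I_P$ for some $P$. Then $\nu$ refines $\operatorname{ord}_P$, so $\xi$ is the flag at the end of the edge and $P$ is the branch $t=0$. But $s$ is a unit at $P$, which contradicts $\chi(s)=1$. Hence $\chi\in J^\circ$, and
$$\Phi\xi_i=\rho(\chi_i')\longrightarrow\rho(\chi')=\Phi\xi.$$
This proves continuity.

Any two special points over $\mathfrak p$ lie on a common skeleton, which is connected. With symmetry, this gives the bijection of places.

In the case of good reduction, the image of $[\xi_1,\xi_2]$ is a path, so it contains $[\Phi\xi_1,\Phi\xi_2]$. Only special points have special images. This proves one implication, and symmetry gives the other. ∎

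### 4.3. Residue fields

**Proposition 7.** *We can identify $k'$ with $k$, and each $k(P')$ with $k(P)$ over $k$, so that $\Phi(P,\mathfrak P)=(P',\mathfrak P)$ and each $\alpha_P$ is a scalar $\varepsilon_P$.*

*Proof.* Call a flag $(P,\mathfrak P)$ over $\mathfrak p$ *split* if $\mathfrak p$ splits completely in $k(P)$. Equivalently, $P$ has at least as many flags over $\mathfrak p$ as over any other place. So $\Phi$ preserves split flags. A theorem of Moret-Bailly [MB, Thm 1.3] says that every nonempty open subset of $C(k_{\mathfrak p})$ contains a split flag.

Discard finitely many $\mathfrak p$, so that both curves have good reduction and local points. Let $q$ be the norm of $\mathfrak p$. For a vertical divisor $v$ over $\mathfrak p$, let $b(v)$ be the number of components of $X_{\mathfrak p}\setminus\{v\}$ that meet $C(k_{\mathfrak p})$. These components are open. So $b(v)$ counts the classes of split flags under the relation $v\notin[\xi_1,\xi_2]$, and Proposition 6 gives $b(\Phi v)=b(v)$.

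In a rational residue disc, the rational points span the tree of cosets of the ideals $\pi^r\mathcal O_{k_\mathfrak p}$. Hence $b(v)\le q+1$ for $v\ne o$, with equality infinitely often. It follows that $\mathfrak p$ and $\mathfrak p'$ have the same norm.

Lemma 4 now gives $\alpha_P=\varepsilon_P\sigma_{P*}$ for every $P$, where $\sigma_P:k(P)\to k'(P')$ induces $\Phi$ on places. The subfields $k$ and $\sigma_P^{-1}k'$ define the same partition of the places of $k(P)$. Over a completely split rational prime $p$, places are just embeddings into $\mathbb Q_p$. So Galois theory gives $\sigma_Pk=k'$. For the same reason the isomorphisms $\sigma_P|_k$, which all induce $\mathfrak p\mapsto\mathfrak p'$, coincide. ∎

We make these identifications from now on.

### 4.4. Distances

For a vertical divisor $v$ with value group $\mathbb Z$, put $e(v)=v(\pi)$.

**Lemma 8.** $e(\Phi v)=e(v)$.

*Proof.* On an adapted model, choose distinct closed points $z_i$ lying on the component $v$ and on no other. Take regular parameters $s_i,t_i$ at $z_i$, with $s_i$ defining $v$. The branch $t_i=0$ gives a flag $\xi_i=(P_i,\mathfrak P_i)$ with $e(\mathfrak P_i/\mathfrak p)=e(v)$.

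Choose $\chi_i\in I_{\xi_i}$ with $\chi_i(s_i)=1$. It lies in $J^\circ$. A fixed $h\in K^\times$ is $s_i^{v(h)}$ times a unit at $z_i$ for large $i$. Hence $\chi_i\to\chi_v$, and continuity of $\rho$ gives $\Phi\xi_i\to\Phi v$.

By Proposition 7, the finite values of $\operatorname{val}_{\Phi\xi_i}$ lie in $e(v)^{-1}\mathbb Z$. So those of $\operatorname{val}_{\Phi v}$ do too, which means $e(\Phi v)\mid e(v)$. Symmetry gives equality. ∎

Fix three closed points of $C$. Choose a finite set $S$ of rational primes such that both curves have smooth projective models over $\mathcal O_k[1/S]$. We also require the three points to have disjoint closures, and likewise their three partners. Write $x^+=\max(x,0)$.

**Proposition 9.** *Consider places $\mathfrak p$ not above $S$.*

(a) *Two flags over $\mathfrak p$ have the same reduction on the smooth model if and only if their images do.*

(b) *Let $h\in K^\times$ and $g\in L^\times$ satisfy $\operatorname{ord}_Ph\ge\operatorname{ord}_{P'}g$ at every zero $P'$ of $g$. There are constants $\gamma_{\mathfrak p}\ge0$, almost all zero, such that*
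$$(\operatorname{val}_{\Phi\xi}g)^+\le(\operatorname{val}_\xi h)^++\gamma_{\mathfrak p}$$
*for all flags $\xi$ over $\mathfrak p$ at which both values are finite.*

*Proof.* (a) Choose one flag over $\mathfrak p$ for each of the three points. The three arcs joining these flags have $o$ as their only common point. So $\Phi o=o'$. Two flags have different reductions exactly when the arc between them contains $o$.

(b) Choose models adapted to the zeros and poles of $h$ and of $g$. Let $\xi_0=(P,\mathfrak P)$, where $P'$ is a zero of $g$, and put $e_0=e(\mathfrak P/\mathfrak p)$. Let $s,t$ be the equations of the edge ending at $\xi_0$, with $s=0$ vertical. Then $\pi$ is a unit times $s^{e_0}$.

Parametrize this edge by $v_r=v_{1,r}$, starting at $v_0=\operatorname{ord}_s$. For rational $r$ we have
$$e(v_r)=e_0\cdot(\text{denominator of }r).$$
The edge ending at $\Phi\xi_0$ has the same description, with the same $e_0$. It shares a terminal segment with $[\Phi v_0,\Phi\xi_0]$.

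By Proposition 6 and Lemma 8, $\Phi$ induces an increasing bijection between terminal intervals of $\mathbb Q$ that preserves denominators. Such a bijection is a translation by an integer. Indeed, it preserves consecutive integers, and between them it preserves the finite ordered set of fractions of each denominator. If both models are the smooth ones, then $\Phi o=o'$ shows that it is the identity on all of $\mathbb Q_{\ge0}$.

For a flag $\xi\ne\xi_0$, put $\lambda(\xi,\xi_0)=\operatorname{val}_\xi t$ if $\xi$ is centred at this crossing, and $\lambda(\xi,\xi_0)=0$ otherwise. By (B2) and (B3),
$$v_r\in[\xi,\xi_0]\iff r\ge e_0\lambda(\xi,\xi_0).$$
Therefore $\lambda(\Phi\xi,\Phi\xi_0)=\lambda(\xi,\xi_0)+O(1)$, with no error for the smooth models.

Factoring $h$ in the local ring at the centre of $\xi$ gives
$$(\operatorname{val}_\xi h)^+=\sum_{\xi_0=(P,\mathfrak P)}(\operatorname{ord}_Ph)^+\,\lambda(\xi,\xi_0)+O(1),$$
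where the sum runs over the flags above $\mathfrak p$ of the zeros of $h$. The error comes only from vertical components of $\operatorname{div}h$. The same formula holds for $g$, and the inequality follows.

For almost all $\mathfrak p$, the smooth models are adapted and the two divisors have no vertical components. Then all errors vanish. ∎

## 5. Curves: algebraicity

Choose nonconstant $f\in K$ and $g\in L$. Enlarge $S$ so that they extend to finite flat maps from the smooth models to $\mathbb P^1$. Put $n=[K:\mathbb Q(f)]$.

Say that $P$ is *over $a$* if $f(P)=a\in\mathbb Z$. Then $[k(P):\mathbb Q]\le n$. Put $\eta_P=g(P')\in k(P)$, which is defined for almost all $P$.

The absolute values $|\cdot|_u$ of $E=k(P)$ are taken to extend the usual ones of $\mathbb Q$, with weights $n_u=[E_u:\mathbb Q_u]/[E:\mathbb Q]$. Let $\operatorname{ht}$ be the absolute logarithmic height.

### Step 1: a height bound

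*For $P$ over $a$, we have $\operatorname{ht}(\eta_P)=O(\log a)$ as $a\to+\infty$.*

The field $k(P)$ has at most $B=n(|S|+1)$ places above $S\cup\{\infty\}$. Fix $B+1$ integers $c$ such that no zero of $g-c$ corresponds to a pole of $f$. For each $c$, choose a nonzero $R_c\in\mathbb Z[T]$ such that Proposition 9(b) applies to $R_c(f)$ and $g-c$.

There is a fixed $\kappa>0$ such that, at each place $u$ above $S\cup\{\infty\}$, at most one $c$ satisfies $|\eta_P-c|_u<\kappa$. So some $c$ satisfies $|\eta_P-c|_u\ge\kappa$ at all these places. Applying Proposition 9(b) at the remaining places gives
$$\operatorname{ht}(\eta_P-c)=\sum_un_u\log^+|\eta_P-c|_u^{-1}\le\log|R_c(a)|+O(1).$$
This proves the bound.

After translating $f$ by an integer, we may assume that $\eta_P$ is defined and $\operatorname{ht}(\eta_P)=O(\log 2a)$ for all $P$ over $a\ge1$.

### Step 2: an algebraic relation

*There is a nonzero $F\in\mathbb Z[T,U]$ with $F(a,\eta_P)=0$ for all $a\ge1$ and all $P$ over $a$.*

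The argument is in the spirit of Perelli and Zannier's work on sequences satisfying congruences [PZ]. Take $N$ large and put $M=\lceil2n\sqrt N\rceil$. All implied constants below are independent of $N$ and $a$.

We first seek $F$, of degree at most $M$ in each variable, satisfying the conditions for $a\le N$. Each condition says that the minimal polynomial of $\eta_P$ divides $F(a,U)$. By Step 1, that minimal polynomial has integer coefficients of size $N^{O(1)}$. Division with remainder gives at most $n^2N$ linear equations in total, with integer coefficients of size $N^{O(M)}$. There are $(M+1)^2\ge4n^2N$ unknowns. Siegel's lemma gives a nonzero solution whose largest coefficient satisfies
$$\log\|F\|=O(\sqrt N\log N).$$

Suppose $a>N$ is least such that $\theta=F(a,\eta_P)\ne0$ for some $P$ over $a$. Let $p<a$ be a prime outside $S$, and let $u$ be a place of $k(P)$ above $p$.

The reduction of the flag $(P,u)$ lies on the finite flat scheme $f^{-1}(a-p)$. So it is also the reduction of a flag of some point $P_1$ over $a-p$. By Proposition 9(a), the two corresponding flags of $C'$ have a common reduction $z$.

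Homogenize $F$ to degree $M$ in $U$. The section $F(a-p,g)$ of $g^*\mathcal O(M)$ vanishes at $P_1'$ by minimality of $a$, and hence at $z$. The section $F(a,g)$ is congruent to it modulo $p$, so it also vanishes at $z$. Since the ramification index of $u$ is at most $n$,
$$|\theta|_u\le p^{-1/n}\max(1,|\eta_P|_u)^M.$$

Use the trivial estimates at all other places. The product formula gives
$$\frac1n\sum_{p<a,\ p\notin S}\log p\ \le\ M\operatorname{ht}(\eta_P)+\log\big((M+1)^2\|F\|a^M\big)=O(\sqrt a\log a).$$
By Chebyshev's estimate, the left side is at least a positive constant times $a$. This is a contradiction when $N$ is large.

### Step 3: the embedding

For a finite extension of $k(f)$, consider the positive integers $a$ for which the place $f=a$ is inert in that extension. By Hilbert's irreducibility theorem, any finitely many of these sets have infinite intersection. Fix a nonprincipal ultrafilter containing them all. "Most $a$" refers to this ultrafilter.

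For most $a$ there is a single point $P_a$ over $a$, and $\varepsilon_{P_a}$ has a fixed value $\varepsilon$. The identification $k(P_a)=k(P_a')$ defines a closed point of $C\times_kC'$ with residue field $k(P_a)$. By Step 2 it lies on the curve $F(f,g)=0$. For most $a$ it is a smooth point of one fixed integral component $Z$, which dominates both factors. Inertness in $k(Z)$ and in $K$ gives
$$[k(Z):k(f)]=[k(P_a):k]=[K:k(f)].$$
So $Z\to C$ is birational, and $Z$ defines an embedding $\tau:L\to K$. For each $y\in L$, we have $(\tau y)(P_a)=y(P_a')$ for most $a$.

Let $x\in K^\times$, and let $y$ represent $\alpha x$. By Proposition 7, the element $h=\tau(y)/x^\varepsilon$ satisfies $h(P_a)\in\pm k(P_a)^{\times\ell}$ for most $a$. If $h$ were nonzero in $V_K$, both extensions $K(\sqrt[\ell]{\pm h})$ would have degree $\ell$, and inertness in them would give a contradiction.

Thus $\tau_*\alpha=\varepsilon$. By symmetry and the reduction in §2, Theorem A holds in transcendence degree one. ∎

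## 6. Higher transcendence degree

Let $K$ and $L$ have transcendence degree at least two, and assume Theorem A in smaller positive degree. Choose a smooth projective model $Y$ of $L$ over its constant field $k'$, with a very ample $\mathcal O(1)$. All degrees refer to $\mathcal O(1)$.

"For general $H$" means: for every sufficiently large $m$, and all $k'$-rational $H$ in some nonempty open subset of $|\mathcal O(m)|$. Finitely many such conditions can be met together.

A prime divisor $H$ on $Y$ corresponds to a prime divisor $v_H$ of $K$, which has residue characteristic zero by Proposition 2. By induction,
$$\alpha_{v_H}=\varepsilon_H\sigma_{H*}\quad\text{for an isomorphism }\sigma_H:Kv_H\to k'(H).$$

**Proposition 10.** *For each $f\in K$ there is a unique $\sigma f\in L$ such that, for general $H$, the element $f$ is integral at $v_H$ and $\sigma_H(\bar f)=(\sigma f)|_H$.*

*Proof.* Uniqueness is clear. The elements with this property form a subring, so we may assume that $f$ is transcendental over $\mathbb Q$.

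*The divisors $Z_a$.* For $a\in\mathbb Q$, let $Z_a$ be the reduced sum of the prime divisors $W\subset Y$ for which $v_W(f-a)$ is positive and prime to $\ell$. Define $Z_\infty$ in the same way using $1/f$. No two of these sums share a component.

If $g_a$ represents $\alpha(f-a)$, then $\operatorname{div}g_a$ modulo $\ell$ has support exactly $Z_a+Z_\infty$. In particular the sums are finite. For $a\ne b$, the divisor of $g_a/g_b$ modulo $\ell$ has support $Z_a+Z_b$. Put $d_a=\deg Z_a$.

Almost all $Z_a$ are nonzero. Indeed, for almost all $a$, some prime divisor $v$ of residue characteristic zero has $v(f-a)=1$. Suppose $Z_a=Z_b=0$ for two such values. Then $g_a/g_b$ is locally on $Y$ a unit times an $\ell$-th power. So $\ell$ divides $v'(g_a/g_b)$, whereas $v((f-a)/(f-b))=1$. This is a contradiction.

Fix five values $a_1,\dots,a_5\in\mathbb Q$ with $Z_{a_i}\ne0$. Call $H\in|\mathcal O(m)|$ *good* if it is smooth and geometrically irreducible, and meets $Z_\infty+\sum Z_{a_i}$ properly in a reduced divisor. By Bertini's theorem this holds on a nonempty open set, for every $m\geq1$.

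For good $H$, the valuation $v_H$ is trivial on $\mathbb Q(f)$. Otherwise some ratio $(f-a_i)/(f-a_j)$, with $i\ne j$, would be a unit with residue algebraic over $\mathbb Q$. The restriction of $g_{a_i}/g_{a_j}$ to $H$ would then have divisor divisible by $\ell$, contrary to goodness.

So $F_H=\sigma_H(\bar f)$ is a nonconstant function on $H$, and $H$ is a component of no $Z_a$. For every $a\in\mathbb Q$,
$$\varepsilon_H\operatorname{div}(F_H-a)\equiv(\operatorname{div}g_a\bmod\ell)|_H\pmod\ell.\tag{$*$}$$

*Comparing degrees.* Let $\deg F_H$ be the degree of the polar divisor of $F_H$. We draw three conclusions from $(*)$.

(i) Suppose $H$ also meets $Z_a\cup Z_\infty\cup\bigcup Z_{a_i}$ in a reduced divisor. Along a component of $Z_a|_H$, the order of $F_H-a$ is prime to $\ell$. The order of $F_H-a_i$, for $a_i\ne a$, is divisible by $\ell$. The two orders differ, so the component is not a pole, and it is a zero of $F_H-a$. Hence $md_a\le\deg F_H$.

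(ii) Fix a good $H$. For almost all $b$, the zero divisor of $F_H-b$ is reduced and shares no component with $Z_\infty|_H$. It then lies in $Z_b$. Hence $\deg F_H\le md_b$ for almost all $b$.

(iii) For $m=1$, the number $\deg F_H$ is bounded independently of the good $H$. Here we use the five-fibre Hurwitz argument of [O2], which has an antecedent in [BT]. Restrict $F_H$ to a general linear curve section of $H$, or to $H$ itself if it is a curve. The genus $\gamma$ of this curve depends only on $(Y,\mathcal O(1))$. By $(*)$, the function $F_H-a_i$ has at most $d_{a_i}+d_\infty$ simple zeros on it. The Riemann–Hurwitz formula gives
$$\tfrac12\sum_{i=1}^5(\deg F_H-d_{a_i}-d_\infty)\le2\deg F_H+2\gamma-2,$$
which bounds $\deg F_H$.

By (i) and (iii), the $d_a$ with $a\in\mathbb Q$ have a maximum $d>0$. By (i) and (ii), almost all of them equal $d$. Fix three values $a,b,c$ of degree $d$. For general $H$, (i) and (ii) give $\deg F_H=md$. So the fibres of $F_H$ over $a,b,c$ are exactly $Z_a|_H$, $Z_b|_H$ and $Z_c|_H$.

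*Extending the function.* Let $\mu\in\mathrm{PGL}_2(\mathbb Q)$ send $a,b,c$ to $0,1,\infty$. Let $\Delta$ be any of $Z_c$, $Z_c-Z_a$ and $Z_c-Z_b$. Since $\dim Y\ge2$, Serre duality and Serre vanishing give $H^i(Y,\mathcal O(\Delta)(-m))=0$ for $i=0,1$ and large $m$. So restriction of sections of $\mathcal O(\Delta)$ to $H$ is bijective.

Hence $\mu(F_H)$ is the restriction of a function $G\in L$ with
$$G\in H^0(Y,\mathcal O(Z_c-Z_a)),\qquad G-1\in H^0(Y,\mathcal O(Z_c-Z_b)).$$
Two such functions differ by a section of $\mathcal O(Z_c-Z_a-Z_b)$. This divisor has degree $-d<0$, so the section is zero. Thus $G$ is independent of $H$, and we take $\sigma f=\mu^{-1}(G)$. ∎

By uniqueness, $\sigma:K\to L$ is a field embedding. It remains to compare $\sigma_*$ with $\alpha$.

A class $h\neq0$ in $V_L$ has nonzero restriction to general $H$. If $h$ is not geometrically an $\ell$-th power, this follows from Bertini's irreducibility theorem for the associated cyclic cover. Otherwise $h$ is represented by a constant, and $k'$ is algebraically closed in $k'(H)$.

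For $f\in K^\times$ and general $H$, the class $\alpha f-\varepsilon_H\sigma_*f$ restricts to zero. There are only finitely many possible scalars, so this class is itself zero for general $H$. Thus every finite subset of $V_K$ admits a common scalar $\varepsilon$ with $\alpha=\varepsilon\sigma_*$ on it. Again by finiteness, one scalar works on all of $V_K$.

By the reduction in §2, Theorem A follows. ∎

## 7. Proof of Theorem B

**(1)** Characters $\chi,\psi$ commute exactly when $\chi(a)\psi(b)=\chi(b)\psi(a)$ for all pairs with $\{a,b\}=0$ in $K_2^M/\ell$. For odd $\ell$, the given map $\alpha$ is therefore admissible, and Theorem A applies.

Let $\ell=2$. By Hilbert irreducibility, a nonsquare of $K$ is a unit with nonsquare residue at infinitely many prime divisors. Put $c=\alpha^{-1}(-1)$. The identity $\{b,-b\}=0$ gives $\{a,-c\}=0$ for all $a\in K^\times$. Taking tame symbols shows that $-c$ is a square.

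So $\alpha$ induces an admissible map on $V$. By Theorem A we may assume that $K=L$ and $\alpha(x)=(-1)^{\lambda(x)}x$, for a homomorphism $\lambda:K^\times\to\mathbb F_2$. If $-1$ is a square, we are done.

Otherwise choose distinct prime divisors $v,w$ at which $-1$ has nonsquare residue. For a uniformizer $t$ of $v$, the tame symbol of $\{\alpha t,\alpha(1-t)\}=0$ gives $\lambda(1-t)=0$. These elements $1-t$ generate $U_v^1$. The same holds at $w$, and $U_v^1U_w^1=K^\times$. Hence $\lambda=0$.

**(2)** Two classes in $H^1(K,\mathbb F_\ell)$ have zero cup product exactly when they are the superdiagonal entries of a homomorphism to $U_3(\mathbb F_\ell)$. So $\mathcal G^c_K$ determines this relation. By Kummer theory and the Merkurjev–Suslin isomorphism $K_2^M(K)/\ell\cong H^2(K,\mu_\ell^{\otimes2})$, it is the relation in (1).

**(3)** Let $\Theta$ be the given isomorphism. Consider open normal subgroups $U$ so small that the fixed fields $K_U$ of $U$ and $L_U$ of $\Theta U$ contain $\mu_\ell$. The group $\mathcal G^c_{K_U}$ is a canonical quotient of $U$. As in (2), we obtain a unique isomorphism $\sigma_U:K_U\to L_U$ that induces the Kummer map of $\Theta|_U$ up to a scalar.

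For $\gamma\in\operatorname{Gal}(\tilde K/K)$, the maps $\sigma_U\gamma$ and $\Theta(\gamma)\sigma_U$ agree on $V$ up to a scalar. So they are equal, by Lemma 3. For $U_1\subset U$, the same lemma applied to embeddings $K_U\to L_{U_1}$ shows that $\sigma_{U_1}$ extends $\sigma_U$. The union of the $\sigma_U$ induces $\Theta$, and it is unique because each $\sigma_U$ is.

**(4)** By Harrison's criterion [GM, Prop. 3.2], isomorphic Witt rings give an isomorphism of square class groups that preserves the value sets of binary forms. The symbol $\{a,b\}$ vanishes modulo 2 exactly when $\langle a,b\rangle$ represents 1. Now apply (1). ∎
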